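# The cosmic Galois group is the full motivic Galois group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belkale and Brosnan proved that the Laurent coefficients of Igusa zeta functions are periods, in order to show that Feynman integrals are periods. We prove a converse at the level of motives. Every mixed Nori motive over $\mathbb Q$ is a subquotient of a sum of Tate twists of the motives spanned by the Galois conjugates of convergent massless Feynman periods. Consequently Brown's cosmic Galois group is the whole motivic Galois group.

## 1. Introduction

Let $G$ be a connected graph and let $\Psi_G=\sum_T\prod_{e\notin T}\alpha_e$, the sum being over spanning trees. Call $G$ *primitive* if $|E(G)|=k\,h_1(G)$ for an integer $k\ge1$ and the projective integral
$$I_G=\int_{\alpha_e>0}\frac{\Omega}{\Psi_G^{k}},\qquad \Omega=\sum_e\pm\,\alpha_e\bigwedge_{e'\ne e}d\alpha_{e'},$$
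converges. This is the period of a logarithmically divergent massless scalar graph in dimension $2k$.

We also consider Feynman periods in dimension exactly four, allowing numerators. Put $x_0=0$, $x_1=(1,0,0,0)$ and $u_{ij}=|x_i-x_j|^2$. For a Laurent polynomial $P\in\mathbb Q[u_{ij}^{\pm1}]$, set
$$J(P)=\int_{(\mathbb R^4)^{n-1}}P(u)\,d^4x_2\cdots d^4x_n$$
whenever the integral converges absolutely.

These numbers have canonical lifts $I_G^{\mathfrak m}$ and $J^{\mathfrak m}(P)$ to formal periods (§2). A formal period $\xi$ has a *minimal motive* $M(\xi)$, spanned by its Galois conjugates [Br2]. It is a subquotient of every motive of which $\xi$ is a formal period. Thus it retains only the cohomology seen by both the integrand and the domain of integration.

Let $\mathcal M$ be the Tannakian category of Nori motives over $\mathbb Q$, with rational coefficients, and let $\mathcal G$ be its Galois group.

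**Theorem A.** *Every object of $\mathcal M$ is a subquotient of a finite direct sum of Tate twists of motives $M(I_G^{\mathfrak m})$, where the graphs $G$ are primitive and have all valences at most three. The same holds with the motives $M(J^{\mathfrak m}(P))$ in place of the $M(I_G^{\mathfrak m})$.*

**Theorem B.** *The group $\mathcal G$ acts faithfully on each of these two families. Equivalently, each family generates $\mathcal M$ as a Tannakian category. In particular, the cosmic Galois group $C_{0,0}$ of [Br1] is the full motivic Galois group.*

Brown works with systems of realisations rather than Nori motives. The proof applies in both settings (§7). Three consequences follow at once.

1. Every period is a $\mathbb Q[(2\pi i)^{\pm1}]$-linear combination of periods of the motives $M(I_G^{\mathfrak m})$.
2. Up to Tate twist, every simple motive is a composition factor of a single $M(I_G^{\mathfrak m})$. This includes every irreducible Artin motive and $H^1$ of every elliptic curve over $\mathbb Q$.
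3. No proper Tannakian subcategory $\mathcal C\subset\mathcal M$, closed under subquotients, contains all the $M(I_G^{\mathfrak m})$. If the Kontsevich–Zagier period conjecture holds, some real number $I_G$ is therefore not a period of $\mathcal C$.

Theorems A and B are unconditional. They do not assert that every period is a combination of the numbers $I_G$ themselves. They also leave open whether the smaller family of numerator-free primitive $\phi^4$ periods in dimension four is universal.

### Previous results

The Laurent coefficients of Igusa zeta functions, and of Euclidean Feynman integrals with rational data, are periods [BB1, BW].

In the other direction, Belkale and Brosnan [BB2] showed that graph hypersurfaces generate a localisation of the Grothendieck ring of varieties. That theorem involves neither the integrand nor the domain, and it does not see extensions of motives. So it left open which motives the integrals themselves detect.

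Bloch, Esnault and Kreimer [BEK] constructed a motive with period $I_G$. Brown and Schnetz [BS] found a K3 surface in an eight-loop graph, and Brown and Doryn [BDo] showed that the class of its integrand is not of Tate type.

Brown [Br1] defined $C_{0,0}$ and proved that motivic Feynman periods of bounded weight span a finite-dimensional space. This is why Tate twists are needed in Theorem A. The strongest general lower bound I know is Portner's theorem [Po] that all single-valued multiple zeta values are rational combinations of Feynman periods. Those values are periods of mixed Tate motives over $\mathbb Z$.

### Method

There are three steps.

- Logarithms can be inserted into Feynman integrals by adding vertices (§3). Hence the Taylor coefficients of certain multivariable Igusa zeta functions are Feynman periods.
- If a zeta function is injective as a function of its integrand, its Taylor coefficients see the whole motive generated by that integrand (§4). This is the main new idea, and it is what controls the fixed domain of integration.
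- Any hypersurface complement appears in an iterated residue along complex light cones, and convergent integrands generate its top cohomology (§§5–6).

The last step uses von Staudt's constructions, in the spirit of [Mn, BB2], and the twistor description of light cones by incident lines (compare [HMPS]). The logarithm sheaf is that of Beilinson and Deligne [BD]. A motivic Galois theory of Taylor coefficients of Mellin transforms has been announced by Brown, Dupont, Fresán and Tapušković [BDFT]; no result of theirs is used. The $\mathcal D$-module view of Mellin transforms comes from [LS, BBKP].

## 2. Motivic integrals

Varieties, forms and semialgebraic sets are defined over $\mathbb Q$ unless stated otherwise. We use the following facts from [HM, Chapters 9, 10, 13].

- Each pair of varieties gives objects $H^j(X,Y)$ of $\mathcal M$. Pullbacks, connecting maps, Künneth maps and Gysin residues are morphisms.
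- Objects of $\mathcal M$ carry functorial mixed Hodge structures.
- Every object is a subquotient of a finite sum of Tate twists of objects $H^j(X,D)$, with $X$ smooth quasi-projective and $D$ a simple normal crossing (snc) divisor.

We use the Betti fibre functor. The complexified ring of formal periods is $\mathcal O(\mathcal G)\otimes\mathbb C$. It is spanned by the matrix coefficients
$$[M,v,\lambda]:g\mapsto\lambda(gv),\qquad v\in M_{\mathbb C},\ \lambda\in M_{\mathbb C}^\vee,$$
and evaluation at $g=1$ gives the numerical period. If $\lambda$ is rational, $v\mapsto[M,v,\lambda]$ is a morphism of representations $M\to\mathcal O(\mathcal G)$.

We define $M(\xi)$ as the smallest subrepresentation of $\mathcal O(\mathcal G)$ whose complexification contains $\xi$. Let $\mathbb L$ be the character of $\mathbb Q(-1)$. Then
$$M(\xi+\xi')\subset M(\xi)+M(\xi'),\qquad M(c\,\mathbb L^j\xi)\cong M(\xi)(-j)\quad(c\in\mathbb C^\times).\tag{1}$$

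Let $X$ have pure dimension $n$, let $C$ be an oriented semialgebraic $n$-chain in $X(\mathbb R)$, and let $\omega$ be a rational $n$-form that is absolutely integrable on $C$. A *model* is a pair $(W,B)$ such that:

- $W$ is smooth and birational to $X$, and $B\subset W$ is closed of dimension less than $n$;
- $\omega$ is regular on $W$;
- the transform of $C$ has compact closure and has boundary in $B$.

Put
$$\int_C^{\mathfrak m}\omega=[H^n(W,B),\omega,C].$$

Models exist by the argument of [BB1, §2]. Choose a smooth projective birational model on which $\operatorname{div}\omega$ and the boundary of $C$ lie in an snc divisor. Locally $C$ is a sum of orthants, so convergence forces its closure to avoid the polar divisor. Remove that divisor.

The definition is independent of the model. Enlarging $B$ changes nothing, and two models $W_1,W_2$ are dominated by a resolution of the closure of the graph in $W_1\times W_2$. In particular, we recover the lifts of $I_G$ defined in [BEK, Br1].

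Passing to common models also shows that $\int^{\mathfrak m}$ is linear in $\omega$ and in $C$, and is compatible with generically finite maps. By Künneth it is multiplicative on products. Finitely many semialgebraic functions become rational on the Zariski closure of their joint graph. Hence $\int^{\mathfrak m}$ is defined and $\mathbb Q$-linear on absolutely integrable semialgebraic densities, and is invariant under semialgebraic changes of variables.

If a model has motive $\mathbb Q(-j)$, then $\int^{\mathfrak m}=\mathbb L^j\int$. This applies to polynomials on a standard simplex ($j=0$), to the volume of $S^3$ ($j=2$), and to polynomials on the unit ball of $\mathbb R^{4n}$ ($j=2n$).

A factor $\log g$ in a motivic integral means $\int_1^g dt/t$, with a new variable $t$. Such factors preserve absolute convergence, as one sees on a model. The rule $\log gg'=\log g+\log g'$ follows by a change of variables.

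Let $\mathcal S_I$ and $\mathcal S_J$ denote the classes of subquotients of finite sums of Tate twists of the two families in Theorem A. We must show that both equal $\mathcal M$.

## 3. Two operations on Feynman integrals

**Lemma 3.1.** *Suppose $J(P)$ converges absolutely. Then for all integers $a_{ij}\ge0$, the minimal motive of*
$$\int^{\mathfrak m}P(u)\prod_{i<j}(\log u_{ij})^{a_{ij}}\,d^4x_2\cdots d^4x_n$$
*lies in $\mathcal S_J$.*

*Proof.* Put $g_{ij}(y)=|y-x_i|^{-2}|y-x_j|^{-2}$, and identify $\mathbb R^4$ with the quaternions. The substitution $z=(y-x_i)(x_j-x_i)^{-1}$ gives
$$\Big(g_{ij}(y)-\frac{\mathbf 1[\,|y-x_i|^2>u_{ij}]}{|y-x_i|^4}\Big)d^4y=\Big(\frac1{|z|^2|z-1|^2}-\frac{\mathbf 1[\,|z|>1]}{|z|^4}\Big)d^4z.$$
The right side is absolutely integrable and independent of $x,i,j$.

Subtract the same identity for the pair $ik$, and use polar coordinates with $t=|y-x_i|^2$ on the remaining shell. For any integrable semialgebraic density $\mu$ in the other variables, we get an identity of absolutely convergent integrals
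$$\int^{\mathfrak m}\mu\,(g_{ij}-g_{ik})\,d^4y=(\pi\mathbb L)^2\int^{\mathfrak m}\mu\,(\log u_{ik}-\log u_{ij}).$$
Since $u_{01}=1$, telescoping shows that a factor $(\pi\mathbb L)^2\log u_{ij}$ can be replaced by $(g_{01}-g_{ij})\,d^4y$. Do this for each logarithm, regarding each $y$ as a new vertex, and apply (1). ∎

The next lemma is the usual passage to Schwinger parameters, carried out on formal periods. Compare [Pa, Po].

**Lemma 3.2.** $\mathcal S_J\subset\mathcal S_I$.

*Proof.* Let $x_1$ vary, and insert powers of $u_{01}$ to make $P$ homogeneous of degree $-2n$. Write $P=P_0/\prod_eu_e^\nu$, where $e$ runs over the edges of $K_{n+1}$, $P_0$ is a polynomial and $\nu\ge1$. Consider the density
$$P_0(u)\prod_e\alpha_e^{\nu-1}\,d\alpha\,d^4x_1\cdots d^4x_n\quad\text{on}\quad\Big\{\alpha_e>0,\ \sum_e\alpha_eu_e\le1\Big\}.$$
It is invariant under $(x,\alpha)\mapsto(\lambda x,\lambda^{-2}\alpha)$. We integrate the quotient density on two slices.

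On $|x_1|=1$, substitute $\beta_e=\alpha_eu_e$ and rotate by the quaternion $x_1^{-1}$. The integral converges absolutely and is a nonzero rational multiple of $(\pi\mathbb L)^2J^{\mathfrak m}(P)$.

On $\alpha_{01}=1$, write $\sum\alpha_eu_e=\sum\Lambda_{ij}(\alpha)\,x_i\cdot x_j$ and substitute $x=\Lambda^{-1/2}y$. The variable $y$ now ranges over the unit ball. Expand in monomials in $y$. Each term is integrable, because all norms on a finite-dimensional space of polynomials are equivalent. So we may integrate out $y$ termwise by the product rule. By Wick's formula the result is
$$(\pi\mathbb L)^{2n}\int^{\mathfrak m}\frac{A(\alpha)\,\Omega}{(\det\Lambda)^k}$$
for some $k\geq 2$ and a homogeneous $A\in\mathbb Q[\alpha]$. This integral converges absolutely.

The polynomial $\det\Lambda=\sum_T\prod_{e\in T}\alpha_e$ has positive coefficients. Rescaling the variables by positive constants $t_e$ therefore changes it by a factor bounded above and below. So the integral with numerator $A(t\alpha)$ also converges. Taking linear combinations over $t$ shows that each monomial of $A$ gives a convergent integral. After $\alpha_e\mapsto1/\alpha_e$ we have a rational combination of convergent integrals
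$$\int^{\mathfrak m}\prod_e\alpha_e^{\nu_e-1}\,\frac{\Omega}{\Psi_G^k},\qquad\nu_e\in\mathbb Z,\tag{2}$$
with $G=K_{n+1}$.

If a vertex has valence at least four, split it into two vertices of valence at least three, joined by a new edge $e$. The new graph $G'$ is again 2-connected, and $\Psi_{G'}=\alpha_e\Psi_{G'\setminus e}+\Psi_G$. The identity
$$\frac1{\Psi_G^k}=\int_0^\infty\frac{k\,\Psi_{G'\setminus e}}{\Psi_{G'}^{k+1}}\,d\alpha_e$$
follows from the change of variable $v=(\Psi_G/\Psi_{G'})^k$. It expresses (2) as a positive combination of integrals (2) for $G'$. So we may assume that all valences are at most three.

Convergence forces every $\nu_e\ge1$. Replacing each edge $e$ by a path of $\nu_e$ edges gives a primitive graph, whose motivic period is (2) divided by $\prod(\nu_e-1)!$. Apply (1). ∎

## 4. What the Taylor coefficients of a zeta function detect

Let $U$ be smooth and affine of pure dimension $d$, and let $f_1,\dots,f_r$ be units on $U$. Let
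$$\widehat U=\{(x,\ell)\in U(\mathbb C)\times\mathbb C^r: e^{\ell_i}=f_i(x)\},$$
a covering with group $\mathbb Z^r$. Fix $c\in H_d(\widehat U,\mathbb Q)$. For $\eta\in\Omega^d(U_{\mathbb C})[s_1,\dots,s_r]$ define the entire function
$$Z_c(\eta)(s)=\int_c f^s\eta(s).$$
It vanishes on the image of $\nabla=d+\sum s_i\,d\log f_i$.

For $a\in\mathbb N^r$, let $Y_a=U\times\mathbb G_m^{|a|}$, with coordinates $t_{ij}$ for $1\le j\le a_i$. Let $B_a$ be the union of the divisors $t_{ij}=1$ and $t_{ij}=f_i$. Define
$$\Phi_a:\widehat U\times[0,1]^{|a|}\to Y_a(\mathbb C),\qquad t_{ij}=e^{\tau_{ij}\ell_i}.$$
For $\omega\in\Omega^d(U)$, put $\Theta_a=\omega\wedge\bigwedge dt_{ij}/t_{ij}$ and
$$\xi_a(\omega,c)=\big[H^{d+|a|}(Y_a,B_a),\ \Theta_a,\ \Phi_{a*}(c\times[0,1]^{|a|})\big].$$
This formal period lifts $\partial_s^aZ_c(\omega)(0)$.

**Proposition 4.1 (detection).** *Let $\rho:H^d(U)\to V$ be a morphism of motives such that, for all $\eta$,*
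$$Z_c(\eta)\equiv0\ \Longrightarrow\ \rho[\eta(0)]=0.\tag{3}$$
*Then for every $\omega\in\Omega^d(U)$, the submotive of $V$ generated by $\rho[\omega]$ is a subquotient of a finite sum of motives $M(\xi_a(\omega,c))(|a|)$.*

*Proof.* **Step 1: logarithm motives.** Consider the family of pairs
$$\big(\mathbb G_m\times\mathbb A^1,\ \{(1,0),(f_i,1)\}\big)$$
over $U$. Its fibrewise cohomology is concentrated in degree one. After twisting by $\mathbb Q(1)$ it is the Kummer variation $K_i$.

The underlying connection of $K_i$ is $\mathcal O_U[\epsilon]/(\epsilon^2)$ with $d+\epsilon\,d\log f_i$. Here $1=[dt/t]$ spans $F^0$, and $\epsilon$ has Hodge type $(-1,-1)$. The path $\tau\mapsto(e^{\tau\ell_i},\tau)$ gives the functional $v\mapsto\partial_\epsilon(f_i^\epsilon v)|_{\epsilon=0}$.

Take the fibre product over $U$ of $a_i$ copies of this family for each $i$. Its cohomology in degree $d+|a|$, twisted by $\mathbb Q(|a|)$, is $H^d(U,\bigotimes K_i^{\otimes a_i})$. Permutations of the factors cut out a direct summand
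$$M_a=H^d\Big(U,\bigotimes_i\operatorname{Sym}^{a_i}K_i\Big)\in\mathcal M.$$
Setting $s_i=\sum_j\epsilon_{ij}$ identifies its complexification with
$$H^d\big(\Omega^\bullet(U_{\mathbb C})\otimes R_a,\nabla\big),\qquad R_a=\mathbb C[s]/(s_1^{a_1+1},\dots,s_r^{a_r+1}).$$

Forgetting the marked sections in one factor and taking the residue at $t=0$ sets one $\epsilon_{ij}$ to zero. So for $a\le a'$ the truncation maps $M_{a'}\to M_a$ are morphisms of motives. Note that $M_0=H^d(U)$.

The cycle $c$ and the paths above define a functional $\lambda_a$ on $M_a$, rational up to a power of $2\pi i$, with
$$\lambda_a[\eta]=\partial_s^aZ_c(\eta)(0).$$
Projecting away the factors $\mathbb A^1$ shows that
$$[M_a,[\omega],\lambda_a]=\mathbb L^{-|a|}\xi_a(\omega,c).\tag{4}$$

**Step 2: $F^0M_a$ stays finite-dimensional.** Choose a smooth projective compactification $\overline U$ with snc boundary $D$. The canonical extension of our unipotent variation is $\mathcal O_{\overline U}\otimes R_a$, and its $F^{-j}$ consists of the polynomials of degree at most $j$. The Hodge filtration on its cohomology is induced by the filtered logarithmic de Rham complex [HZ, §8; Sa].

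Consider the subcomplex and the finite-dimensional space
$$C^j=\Omega^j_{\overline U}(\log D)\otimes\mathbb C[s]_{\le j},\qquad \mathsf H=\mathbb H^d(\overline U,(C^\bullet,\nabla)).$$
Neither depends on $a$. The space $\mathsf H$ maps compatibly to all the $M_{a,\mathbb C}$. When every $a_i\ge d$, the complex $C^\bullet$ is exactly $F^0$ of the logarithmic complex, so the image of $\mathsf H$ is $F^0M_a$.

Since $U$ is affine, the restriction of any $z\in\mathsf H$ to $U$ is represented by some $\eta_z\in\Omega^d(U_{\mathbb C})[s]$. This single polynomial form represents the image of $z$ in every $M_a$.

**Step 3: conclusion.** As $\mathsf H$ is finite-dimensional, we can choose $a'$ with all $a'_i\ge d$ such that the $\lambda_a$ with $a\le a'$ span the same subspace of $\mathsf H^\vee$ as all the $\lambda_a$. After rescaling, these functionals define a morphism of representations
$$\varphi:M_{a'}\longrightarrow\bigoplus_{a\le a'}\mathcal O(\mathcal G).$$
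Let $K$ be its kernel. We claim that $K\to H^d(U)\to V$ is zero.

We have $H^d(U)_{\mathbb C}=F^0H^d(U)$. By strictness of morphisms of mixed Hodge structures, $K_{\mathbb C}$ and $F^0K$ have the same image in $H^d(U)_{\mathbb C}$. An element of $F^0K$ comes from some $z\in\mathsf H$ with $\lambda_a(z)=0$ for all $a\le a'$, hence for all $a$. All Taylor coefficients of $Z_c(\eta_z)$ therefore vanish. By (3), $\rho[\eta_z(0)]=0$, which proves the claim.

So $M_{a'}\to V$ factors through $\varphi(M_{a'})$. By (4), $\varphi[\omega]$ generates a submotive of $\bigoplus_{a\le a'}M(\xi_a)(|a|)$. This submotive maps onto the one generated by $\rho[\omega]$. ∎

We next replace a real domain of integration by a compact cycle $c$, as in Pochhammer's construction.

**Proposition 4.2.** *Suppose $\sigma=U(\mathbb R)$ is oriented and $f$ maps it properly to $\mathbb R_{>0}^r$. Then there are $c\in H_d(\widehat U,\mathbb Q)$ and a nonzero Laurent polynomial $\Delta$ such that, for every $\omega\in\Omega^d(U)$ absolutely integrable on $\sigma$,*
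$$\sum_a\xi_a(\omega,c)\frac{s^a}{a!}=\Delta(e^{2\pi i\mathbb Ls})\sum_a\frac{s^a}{a!}\int_\sigma^{\mathfrak m}\omega\prod_i(\log f_i)^{a_i}.\tag{5}$$

*Proof.* **The cycle.** Remove from $\overline U$ the boundary components that have no real point. Call the result $W$, and put $D'=W\setminus U$. Then $W(\mathbb R)$ is compact. Each component of $D'$ is smooth and has a real point, so its real points are Zariski dense. Hence every integrable $\omega$ is regular on $W$. By properness of $f$ on $\sigma$, along each component of $D'$ some $f_i$ has a zero or a pole.

Let $W^{\log}$ be the real oriented blow-up of $W(\mathbb C)$ along the components of $D'$. It is a manifold with corners with interior $U(\mathbb C)$. Our covering extends to $\widehat W\to W^{\log}$, and $H_*(\widehat W)=H_*(\widehat U)$. Using real logarithms, the closure of $\sigma$ defines a class $[\sigma]\in H_d(\widehat W,\partial\widehat W)$.

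The homology of $\partial\widehat W$ is torsion over $\mathbb Q[\mathbb Z^r]$. Indeed, $\partial W^{\log}\to D'(\mathbb C)$ is proper and its fibres are tori. The rank one local system over the fraction field of $\mathbb Q[\mathbb Z^r]$ is nontrivial on each fibre, so it has no cohomology. Thus, for some $\Delta\ne0$, the class $\Delta[\sigma]$ is the image of a class $c\in H_d(\widehat U)$.

**The identity.** Let $\mathcal I$ be the ideal of $D'$. Choose $N$ so that all sections of $\mathcal I^Nf_i^{\pm1}$ are regular and vanish on $D'$. Put
$$\mathcal Y_a=\operatorname{Spec}_W\mathcal O_W[\mathcal I^Nt_{ij}^{\pm1}],\qquad\mathcal B_a=B_a\cup(\mathcal Y_a\setminus Y_a).$$
Over $U$ this is the pair $(Y_a,B_a)$. On the image of $\Phi_a$, the modulus $|t_{ij}|$ lies between $1$ and $|f_i|$. So $\Phi_a$ extends continuously to $\widehat W\times[0,1]^{|a|}\to\mathcal Y_a(\mathbb C)$, and it sends the boundary into $\mathcal B_a$.

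Resolve $\mathcal Y_a$, without changing $Y_a$, so that the complement of $Y_a$ is snc. By excision the relative cohomology is unchanged. The form $\Theta_a$ is regular on the resolution: it is a logarithmic form times a local equation of $D'$, and that equation vanishes on the whole complement of $Y_a$. We may therefore compute $\xi_a$ on this pair, with $\Delta[\sigma]$ in place of $c$.

On the translate of $\sigma$ by $\nu\in\mathbb Z^r$, the path of $t_{ij}$ is homotopic to $\nu_i$ unit circles followed by the segment $[1,f_i]$. The homotopy can be chosen to keep $|t_{ij}|$ between $1$ and $f_i$, so it extends over the boundary.

The chain in which every factor is a segment gives $\int_\sigma^{\mathfrak m}\omega\prod(\log f_i)^{a_i}$, because our resolved pair is a model for that integral. Each circle contributes a factor $2\pi i\mathbb L$, by Künneth and the natural map $\mathcal Y_{a-1_i}\times\mathbb G_m\to\mathcal Y_a$. The translate therefore contributes
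$$\int_\sigma^{\mathfrak m}\omega\prod_i(\log f_i+2\pi i\mathbb L\nu_i)^{a_i}.$$
Summing over the terms of $\Delta$ gives (5). ∎

## 5. Light cones compute any polynomial

Let $\mathcal Q\subset\mathbb P^5$ be the quadric of the form $\langle X,X\rangle=|x|^2-X^+X^-$, where $X=(X^+,X^-,x)$. It compactifies $\mathbb A^4$ through $x\mapsto(1,|x|^2,x)$, and $\mathcal Q(\mathbb R)=S^4$.

Fix the vectors $X_0,X_1$ corresponding to $x_0,x_1$, and $X_\infty=(0,1,0)$. Let $(X_2,\dots,X_n)$ vary in $\mathcal X=\mathcal Q^{n-1}$. We call $\infty,0,1,\dots,n$ the *vertices*. Put
$$u_{ij}=-2\langle X_i,X_j\rangle,\qquad D_{ij}=\{u_{ij}=0\}\subset\mathcal X.$$
In the affine chart this agrees with the earlier $u_{ij}$, and $u_{i\infty}=1$. The stabiliser of the three fixed points in $\operatorname{Aut}\mathcal Q$ is $\Gamma=O(3)$.

Let $\mathrm{Gr}$ be the Klein quadric of lines in $\mathbb P^3$. Two lines meet exactly when their Plücker vectors are orthogonal. The forms defining $\mathrm{Gr}$ and $\mathcal Q$ have the same discriminant, so both geometric components of $\operatorname{Isom}(\mathrm{Gr},\mathcal Q)$ are defined over $\mathbb Q$. Choose one.

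Use affine coordinates $(x,y,z)$ on $\mathbb P^3$. On the quadric surface $z=xy$, let $l_0,l_1,l_\infty$ be the rulings $x=0,1,\infty$. Let $\mathrm{Fr}$ be the variety of isomorphisms in the chosen component that send these lines to $X_0,X_1,X_\infty$. By Witt's theorem, $\mathrm{Fr}$ is a torsor under $SO(3)$. So $H^3(\mathrm{Fr})$ has rank one and is spanned by an invariant volume form $\kappa$.

**Proposition 5.1.** *Let $F\in\mathbb Z[w_1,\dots,w_m]$ be homogeneous and nonconstant. There are an integer $n$, a Zariski neighbourhood $S$ of $0$ in $\mathbb A^m$, morphisms $L_2,\dots,L_n:S\to\mathrm{Gr}$, a set $E_0$ of pairs of vertices, and one further pair $e_*$, with the following properties. Put $L_i=l_i$ for $i=0,1,\infty$, and*
$$\psi:\mathrm{Fr}\times S\to\mathcal X,\qquad\psi(g,w)=(gL_i(w))_{2\le i\le n}.$$

(a) *The map $\psi$ is an open immersion into $\bigcap_{e\in E_0}D_e$. Along its image these divisors are smooth and meet transversally.*

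(b) *The divisor $\psi^*D_{e_*}$ is the divisor of $F$.*

(c) *If $ij\in E_0\cup\{e_*\}$, then $L_i(0)\ne L_j(0)$.*

(d) *There are 64 vertices among $2,\dots,n$, called* references, *whose lines at $w=0$ are pairwise skew. Any six of these lines have independent Plücker vectors, and no twenty lie on a quadric section of $\mathrm{Gr}$.*

*Proof.* Work over the local ring $R=\mathbb Q[w]_{(w)}$; "reduction" means setting $w=0$. We build a list of lines over $R$, starting from $l_0,l_1,l_\infty$. Repetitions are allowed.

Each new line $L$ is *attached* to three or four earlier lines that it meets and whose reductions differ from that of $L$. These pairs form $E_0$. We require the differentials of these incidence conditions, with respect to $L$, to be independent at $w=0$.

To test this, regard $L$ as a two-dimensional vector space, so that $T_L^*\mathrm{Gr}=L\otimes L^\perp$. If a line meets $L$ at $P$ and spans the plane $\Pi$ with it, the differential of its incidence condition is $P\otimes\Pi$. In particular, two lines through $P$ that are not coplanar together with $L$ give a basis of $P\otimes L^\perp$.

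First add the three rulings $y=0,1,\infty$, each attached to $l_0,l_1,l_\infty$. For each, the three points and the three planes are distinct, so the differentials are independent.

Call an $R$-point *marked* if it lies on three listed lines with non-coplanar reductions. Join each of the nine intersection points of our six rulings to another that shares no ruling with it. The join lies in neither tangent plane, so it can be attached to the four rulings through its endpoints. All nine points are now marked. They span $\mathbb P^3$, and they include
$$(0,0,0),\quad(1,0,0),\quad(0,1,0),\quad(1,1,1)$$
and the points at infinity on the three axes.

Two operations are now available.

- *Join.* Let $P,P'$ be marked points with distinct reductions. Among the three lines marking $P$, two are not coplanar with $PP'$ after reduction, and likewise at $P'$. Add $PP'$, attached to these four lines.
- *Intersect.* Let $P$ lie on two listed lines with distinct reductions. Choose a marked point $P'$ whose reduction is outside their plane. Add $PP'$, attached to those two lines and to two suitable lines through $P'$. Then $P$ is marked.

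For each $i\le m$, add the line $x=w_i,\ z=0$. Attach it to the $x$-axis and to two suitable lines through its point at infinity. Then mark $(w_i,0,0)$.

In the plane $z=0$ we can construct the point $(1,1)$, the diagonal and the line at infinity. Let $\Sigma$ be the set of $a\in R$ such that $(a,0)$ can be marked by the two operations. Using the diagonal and parallels to the axes, $(a,b)$ can be marked if and only if $a,b\in\Sigma$.

For $a,b,c\in\Sigma$, draw through $(0,c)$ the parallel to the join of $(0,0)$ and $(1,a)$. It meets $x=b$ at $(b,ab+c)$, so $ab+c\in\Sigma$. For $a=c=1$ it meets the $x$-axis at $(-1,0)$. In all these steps the points joined, and the lines intersected, have distinct reductions. Hence $\Sigma\supset\mathbb Z[w]$.

For integers $a,b$, parallels to the axes lead from $(1,1,1)$ to $(a,1,1)$ and then to $(a,b,1)$. The joins of integer points $(a,b,1)$ and $(a',b',0)$ are Zariski dense in $\mathrm{Gr}$. Since $h^0(\mathrm{Gr},\mathcal O(2))=20$, we can add 64 of them satisfying (d).

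Finally add the $z$-axis and the line $x=F(w),\ z=0$, and let $e_*$ be this pair. Their Plücker pairing is $\pm F$. This gives (b), and (c) holds by construction.

It remains to prove (a). The Jacobian matrix of the equations in $E_0$ is block triangular with surjective diagonal blocks. Exactly $3+m$ lines were attached by three conditions, and all others by four. After shrinking $S$, the intersection is therefore transversal of dimension $3+m$ along the image of $\psi$.

The map $\psi$ is injective on geometric points. Indeed, the images of the six rulings determine $g$, because the nine points contain a projective frame, and the lines $x=w_i,\ z=0$ then determine $w$. An injective morphism between smooth varieties of the same dimension in characteristic zero is an open immersion. ∎

## 6. Hypersurface complements occur in Feynman periods

Let $F$ be as above, with $m\ge2$, and put $\mathbb P_F=\mathbb P^{m-1}\setminus\{F=0\}$. This section proves:

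**Proposition 6.1.** *The motive $H^3(\mathrm{Fr})\otimes H^{m-1}(\mathbb P_F)$ lies in $\mathcal S_J$.*

### 6.1 The variety and its units

Take the configuration of Proposition 5.1 and a complex point $p\in\psi(\mathrm{Fr}\times\{0\})$. Let $E_1$ be the set of pairs with $u_{ij}(p)\ne0$; we call such vertices *skew*. The elements of $E=E_0\cup\{e_*\}\cup E_1$ are called *edges*. Put
$$U_1=\mathcal X\setminus\bigcup_{e\in E_1}D_e,\qquad U=\mathcal X\setminus\bigcup_{e\in E}D_e,\qquad d=4(n-1).$$
By (d), each vertex is skew to all but at most five references. Hence $E_1$ is a connected graph. Both $U_1$ and $U$ are complements of ample divisors, so they are affine.

Call a Laurent monomial in the $u_e$, $e\in E$, *balanced* if it has degree zero in each of $X_2,\dots,X_n$. Balanced monomials are $\Gamma$-invariant units on $U$, positive on $U(\mathbb R)$. Let $f_1,\dots,f_r$ generate the group they form. They define a map $f:U\to T=\mathbb G_m^r$.

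For $2\le i\le n$, choose distinct references $k,l$ skew to $i$ and put $\mu_i=u_{ik}u_{il}/u_{kl}$. This has degree two in $X_i$ and degree zero in the other vectors. Since $K_{\mathcal Q}=\mathcal O(-4)$, the form given in the affine chart by
$$\omega_0=\prod_{i=2}^n\mu_i^{-2}\,d^4x_i$$
is regular and nowhere zero on $U_1$. Use it to orient $\sigma=U(\mathbb R)$. It is $SO(3)$-invariant. The element $\iota=-1\in O(3)$ multiplies it by $\varepsilon=(-1)^{n-1}$.

Let $h$ be the product of the Gram determinants of all sets of six references, divided by powers of the $\mu_k$ so as to have degree zero in each vector. Then $h$ is a Laurent polynomial in $f$, it is regular on $U_1$, and $h(p)\ne0$. A subscript $h$ denotes the locus $h\ne0$. Shrink $S$ so that $\psi$ lands in $(U_1)_h$.

**Lemma 6.2.** *The group $\Gamma$ acts freely on $(U_1)_h$. The map $f:U_h\to T_h$ is a $\Gamma$-torsor over a smooth, geometrically irreducible closed subvariety.*

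*Proof.* An element fixing a point multiplies each $X_i$ by a scalar $\lambda_i$. We have $\lambda_0=1$ and $\lambda_i\lambda_j=1$ for $ij\in E_1$, so all $\lambda_i=1$. The references span the six-dimensional space, so the element is trivial. By Luna's slice theorem, $(U_1)_h$ and $U_h$ are torsors over their affine quotients, which are smooth.

It remains to show that the $f_i^{\pm1}$ and $h^{-1}$ generate $\mathcal O(U_h)^\Gamma$. By the first fundamental theorem for $O(3)$, an invariant is a degree-zero polynomial in all the $u_{ij}$, the $u_e^{-1}$ for $e\in E$, and $h^{-1}$.

If $ij$ is not an edge, expand $X_i$ in a basis of six references skew to $i$, and $X_j$ in a basis of six references skew to $j$. This expresses $u_{ij}$ homogeneously through edge variables and inverses of Gram determinants of references, as required. ∎

### 6.2 A convergence factor

**Lemma 6.3.** *The map $f:\sigma\to\mathbb R_{>0}^r$ is proper. There is a Laurent polynomial $b$ in $f$, with rational coefficients, that is regular on $U_1$, bounded on $\sigma$, and satisfies $b(p)=1$. Moreover, for every $\omega\in\Omega^d(U)$, the form $b^N\omega$ is absolutely integrable on $\sigma$ for all large $N$.*

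*Proof.* Let $ij$ be an edge and let $k,l$ be distinct references skew to both $i$ and $j$. Put
$$A=u_{ij}u_{kl},\quad B=u_{ik}u_{jl},\quad C=u_{il}u_{jk},\qquad b_{ijkl}=1-\frac{(B+C-A)^2}{4BC}.$$
This function is regular on $U_1$ and is a Laurent polynomial in $f$.

On real points, Ptolemy's inequality says that $\sqrt A,\sqrt B,\sqrt C$ are the sides of a possibly degenerate triangle. Then $b_{ijkl}$ is the squared sine of the angle opposite $\sqrt A$. Hence
$$0\le b_{ijkl}\le\min(1,A/B).\tag{6}$$

*Claim: given an edge $ij$, any set of 32 references not containing $i$ or $j$ contains such a pair $k,l$ with $b_{ijkl}(p)\ne0$.*

At least 22 of these references are skew to both $i$ and $j$. Choose one as $k$. At $p$, the points $X_i,X_j,X_k$ are distinct, by (c) and the definition of $E_1$. They are linearly independent, since a line through three points of $\mathcal Q$ lies in $\mathcal Q$, whereas $u_{ik}\ne0$.

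Therefore $4BC-(B+C-A)^2$, as a function of $X_l$, is a nonzero quadratic form of rank at most three. It is not a multiple of the equation of $\mathcal Q$. By (d) it vanishes on at most 19 of the remaining 21 references. This proves the claim.

Let $b$ be the product of all the $b_{ijkl}$ that do not vanish at $p$, divided by its value at $p$. This value is rational because the lines $L_i(0)$ are rational.

Consider a sequence in $\sigma$ converging to a point of $\mathcal X(\mathbb R)\setminus\sigma$. The endpoints of some edge tend to a common point of $S^4$. Divide the vertices into those tending to this point and the rest. Both parts contain an edge, because the second contains at least two of $0,1,\infty$.

One part contains at least 32 references. Choose an edge $ij$ in the other part, and choose $k,l$ by the claim. Along the sequence $A/B\to0$. As $A/B$ is a balanced monomial, this proves properness. By (6) it also shows that $b\to0$.

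Thus $b$ extends by zero to a continuous semialgebraic function on the compact manifold $\mathcal X(\mathbb R)$. By the Łojasiewicz inequality [BCR, §2.6], $b^N\omega$ is bounded for large $N$. ∎

Proposition 4.2 now provides $c$ and $\Delta$. Replace $c$ by $(c+\varepsilon\iota_*c)/2$. Since $\iota_*\sigma=\varepsilon\sigma$ and $f\circ\iota=f$, identity (5) still holds. We now also have $Z_c(\iota^*\eta)=\varepsilon Z_c(\eta)$.

### 6.3 Injectivity of the zeta function

**Lemma 6.4.** *If $Z_c(\eta)\equiv0$, then $\eta(0)+\varepsilon\iota^*\eta(0)$ is exact on $U_h$.*

*Proof.* Work over $\mathbb C$. The space
$$\mathcal N=\Omega^d(U)[s]\big/\nabla\Omega^{d-1}(U)[s]$$
is the module of global sections of the right $\mathcal D_T$-module $\mathcal H^0f_+\Omega_U^d$. The coordinate $z_i$ of $T$ acts by $\eta(s)\mapsto f_i\,\eta(s+1_i)$, and $z_i\partial_{z_i}$ acts by $s_i$. Under $Z_c$ these operations become a shift of $s$ and multiplication by $s_i$. So $\ker Z_c$ is a $\mathcal D_T$-submodule.

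Let $\mathcal N^\varepsilon$ be the $\varepsilon$-eigenspace of $\iota$, and put $\mathcal K=\mathcal N^\varepsilon\cap\ker Z_c$. Then $\eta+\varepsilon\iota^*\eta\in\mathcal K$.

The localisation $\mathcal N[1/h]$ is given by the same construction for $U_h$. By Lemma 6.2, it is the direct image, under a closed embedding, of the Gauss–Manin connection on $H^3$ of the fibres of an $O(3)$-torsor. Each fibre has two components, exchanged by $\iota$, and each component has one-dimensional $H^3$.

So $\mathcal N^\varepsilon[1/h]$ is the direct image of a rank one connection on a smooth irreducible closed subvariety. By Kashiwara's equivalence [HTT, §1.6] it is a simple module.

Suppose $\mathcal K[1/h]\ne0$. By simplicity it contains $\omega_0$, so $h^N\omega_0\in\mathcal K$ for some $N$. Then
$$\omega=h^{2N}b^{2N'}\omega_0\in\mathcal K\qquad\text{for all }N'\geq 0.$$
For large $N'$ this form is integrable on $\sigma$ and has positive integral. Evaluating (5) at the identity of $\mathcal G$ expresses $Z_c(\omega)$ as a product of two nonzero power series. This contradicts $\omega\in\mathcal K$.

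Hence $\eta+\varepsilon\iota^*\eta$ is $\nabla$-exact on $U_h$. Set $s=0$. ∎

### 6.4 Proof of Proposition 6.1

Let $\rho$ be the composite of the morphisms of motives
$$
\begin{aligned}
H^d(U)&\xrightarrow{(1+\varepsilon\iota^*)/2}H^d(U)\longrightarrow H^d(U_h)\\
&\longrightarrow H^{m+3}\big(\mathrm{Fr}\times(S\setminus\{F=0\})\big)(-|E_0|)\\
&\longrightarrow V:=H^3(\mathrm{Fr})\otimes H^{m-1}(\mathbb P_F)(-|E_0|-1).
\end{aligned}
$$
The third arrow is the iterated residue along the divisors $D_e$, $e\in E_0$, taken in a neighbourhood of the image of $\psi$. It is defined by (a) and (b). The fourth is the residue along the exceptional divisor of the blow-up of $0\in S$, followed by the Künneth isomorphism. By Lemma 6.4, $\rho$ satisfies (3).

We claim that the classes $\rho[\omega]$ of suitable integrable forms span $V_{\mathbb C}$. Since $\mathbb P_F$ is affine, $V_{\mathbb C}$ is spanned by the classes
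$$\kappa\wedge\frac{A(w)\,\Omega}{F^N},\tag{7}$$
where $A\in\mathbb Q[w]$ is homogeneous of degree $\delta=N\deg F-m$ and $\Omega$ is the projective volume form. Fix one such class.

For $e=ij\in E_0\cup\{e_*\}$, put $v_e=u_{ij}u_{kl}/(u_{ik}u_{jl})$, with distinct references $k,l$ skew to both $i$ and $j$. This is an invariant equation for $D_e$ in $U_1$. For $\phi\in\mathcal O(U_1)^\Gamma$ consider
$$\omega=\frac{\phi\,\omega_0}{v_{e_*}^N\prod_{e\in E_0}v_e}\in\Omega^d(U).$$
It satisfies $\iota^*\omega=\varepsilon\omega$. Its iterated residue is $SO(3)$-invariant, so it equals
$$\kappa\wedge\frac{\bar\phi(w)\,\theta(w)\,dw_1\cdots dw_m}{F^N}.\tag{8}$$
Here $\bar\phi=\psi^*\phi$, and $\theta$ is a unit on $S$ that does not depend on $\phi$.

By (a) and Lemma 6.2, the map $S\to(U_1)_h/\Gamma$ induced by $\psi$ is injective on the tangent space at $0$. Also $\mathcal O((U_1)_h)^\Gamma=\mathcal O(U_1)^\Gamma[1/h]$ and $h(p)\ne0$. So $\bar\phi$ can have any prescribed finite jet at $0$. Choose $\phi$ with
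$$\bar\phi\,\theta\equiv A\pmod{(w)^{\delta+1}}.$$
Then (8) has a simple pole along the exceptional divisor, with residue (7) up to sign.

Now multiply $\phi$ by
$$1-(1-b^{N'})^{\delta+1}.$$
Since $b(p)=1$, the congruence is preserved. This factor is $b^{N'}$ times a function bounded on $\sigma$. By Lemma 6.3, the new $\omega$ is integrable for large $N'$. This proves the claim.

In the affine chart each of these forms is $P(u)\,d^4x_2\cdots d^4x_n$ with $P$ a Laurent polynomial, again by the first fundamental theorem. Each $\log f_i$ is an integer combination of the $\log u_{jk}$. By Lemma 3.1, (5) and (1), all the motives $M(\xi_a(\omega,c))$ lie in $\mathcal S_J$.

By Proposition 4.1, the submotive generated by $\rho[\omega]$ lies in $\mathcal S_J$. Finitely many such submotives sum to $V$. ∎

## 7. Proof of the theorems

**Lemma 7.1.** *Every motive is a subquotient of a finite sum of Tate twists of motives $H^{m-1}(\mathbb P_F)$ with $m\ge2$.*

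*Proof.* It suffices to treat $H^j(X,D)$ with $X$ smooth quasi-projective and $D$ an snc divisor.

**Removing $D$.** Write $D=D_1\cup D'$, where $D_1$ is smooth and $D'$ is a union of fewer smooth divisors. Let $z$ be the canonical section of $\mathcal O(D_1)$, and let
$$q:X'=\{(y,y')\in\mathcal O\oplus\mathcal O(D_1):yy'=z\}\longrightarrow X.$$
Then $X'$ is smooth and quasi-projective, and $q^{-1}D'$ is snc. The open subset $y\ne0$ is $X\times\mathbb G_m$, and it contains the section $y=1$. We have isomorphisms
$$H^*(X',q^{-1}D)\cong H^*(X\times\mathbb G_m,D\times\mathbb G_m),\qquad H^*(q^{-1}D,q^{-1}D')\cong H^*(D,D').$$

The first is restriction, and can be checked locally on $X(\mathbb C)$. It is clear away from $D_1$. Over a small polydisc centred on $D_1$ both sides vanish, because the polydisc, its intersection with $D$, and their preimages under $q$ are all contractible. The second isomorphism follows by contracting the cones $yy'=0$ over $D_1$.

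Compare the long exact sequences of the triples $(X',q^{-1}D,q^{-1}D')$ and $(X,D,D')$. The section splits the second off the first. On the complementary summands, the two isomorphisms give
$$H^{j+1}(X',q^{-1}D')\cong H^{j+1}(X,D')\oplus H^j(X,D)(-1).$$
By induction we may assume $D=\varnothing$.

**Passing to a hypersurface complement.** By Jouanolou's device we may assume that $X$ is affine and connected. Embed it in $\mathbb A^N$ with codimension $k\ge1$ and equations $g_i$. The Gysin sequence gives
$$H^j(X)(-k)\cong H^{j+2k-1}(\mathbb A^N\setminus X).$$
The smooth affine hypersurface $\sum y_ig_i=1$ is an affine-space bundle over $\mathbb A^N\setminus X$. Applying the Gysin sequence to it, we find that a twist of $H^j(X)$ is $H^l$ of a hypersurface complement in some affine space, with $l\ge2$. This is also a hypersurface complement in projective space.

If this group is nonzero, the Zariski–Lefschetz theorem [HL] shows that it injects into $H^l$ of the section by a general rational linear subspace $\mathbb P^l$. That section is a $\mathbb P_F$ with $m=l+1$. ∎

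**Proof of Theorem A.** By Proposition 6.1 and Lemma 7.1, $H^3(\mathrm{Fr})\otimes M$ lies in $\mathcal S_J$ for every motive $M$. The motive $H^3(\mathrm{Fr})$ has rank one, so tensoring with it is an equivalence of $\mathcal M$. Hence $\mathcal S_J=\mathcal M$. By Lemma 3.2, $\mathcal S_I=\mathcal M$ as well. ∎

**Proof of Theorem B.** Let $N\subset\mathcal G$ be the kernel of the action on either family. By Theorem A, $N\cap\ker\mathbb L$ acts trivially on every motive, so it is trivial. It contains the commutator group $[\mathcal G,N]$, so $N$ is central.

The Kummer motive $H^1(\mathbb G_m,\{1,2\})$ is a nonsplit extension of $\mathbb Q(-1)$ by $\mathbb Q(0)$. Its Galois group is $\mathbb G_a\rtimes\mathbb G_m$, which has trivial centre. The character $\mathbb L$ factors through this quotient of $\mathcal G$. Hence $N\subset\ker\mathbb L$, and $N=1$.

Finally, the only properties of $\mathcal M$ we used are those listed in §2. They also hold for the Tannakian category generated by the cohomology of varieties inside Brown's category of Betti–de Rham realisations with mixed Hodge structure. So the minimal objects of the $I_G^{\mathfrak m}$ generate that category too, and this statement does not depend on the fibre functor.

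The group $C_{0,0}$ is by definition the quotient of the Tannaka group that acts faithfully on motivic Feynman periods. These include the $I_G^{\mathfrak m}$, so $C_{0,0}$ is the whole group. ∎
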